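\documentclass[12pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\tM}{\tilde M}
\newcommand{\tC}{\tilde C}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\St}{St}

\begin{document}

\title[Flowers with two petals and nets in finite volume]{Geodesic flowers with two petals and geodesic nets on manifolds of finite volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every complete non-compact manifold of dimension $n\geq 2$ with locally convex ends has a non-trivial geodesic flower with at most two petals. It has a periodic geodesic if it is not aspherical, or if one of its ends is cusp-like.

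We also prove that every complete manifold of dimension $n\geq 2$ and finite volume has a non-trivial stationary geodesic net, with no assumption on the ends. The union of these nets is dense for every smooth metric.
\end{abstract}

\maketitle

\section{Main results.}

Throughout the paper $M$ is a connected complete $C^\infty$ Riemannian manifold of dimension $n\geq 2$. Periodic geodesics are non-constant.

\begin{definition}\label{def:ends}
A non-compact $M$ has \emph{locally convex ends} if there are a closed set $C\subset M$ and $\delta>0$ such that:
\begin{enumerate}
\item the \emph{core} $U=M\setminus C$ is non-empty and bounded;
\item every minimizing geodesic of length at most $\delta$ with endpoints in $C$ lies in $C$.
\end{enumerate}
The components of $C$ are at least $\delta$ apart and all meet $\bar U$, so there are finitely many of them. We add the bounded ones to the core, and call the remaining ones the \emph{ends}.
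\end{definition}

This covers the definition of Chambers, Liokumovich, Nabutovsky and Rotman \cite{CLNR}, where the ends are cut off by disjoint closed hypersurfaces that are locally convex to infinity: take for $C$ the union of the closed ends, and make $\delta$ smaller than the distances between the hypersurfaces. Those authors proposed:

\begin{conjecture}[\cite{CLNR}]\label{conj}
If $M$ has locally convex ends, then it has a periodic geodesic.
\end{conjecture}

Their main theorem is a weaker statement about nets. A \emph{geodesic net} is a finite collection of non-constant geodesic segments, called edges, such that at each endpoint the unit vectors pointing into the incident edges add up to zero. As in \cite{CLNR}, edges may cross and may be repeated, so they carry positive integer multiplicities. A net is \emph{non-trivial} if it has an edge. A net with one vertex is a \emph{geodesic flower}, and its edges, counted with multiplicity, are its \emph{petals}. A flower with one petal is a periodic geodesic.

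It is shown in \cite{CLNR} that a manifold with locally convex ends has a non-trivial geodesic flower. The proof bounds the number of petals by a quadratic function of $n$, while Conjecture \ref{conj} asks for one petal. Our main theorem gives two, in all dimensions.

\begin{theorem}\label{thm:two}
Let $M$ have locally convex ends. Then $M$ has a periodic geodesic, or it has infinitely many geodesic flowers with exactly two petals.
\end{theorem}

The first alternative can fail only in a very special situation. By a \emph{lifted end} we mean a component of the preimage of $C$ in the universal cover. Call an end $E$ \emph{cusp-like} if every map of a finite wedge of circles to $E$ is freely homotopic in $E$ to maps of arbitrarily small length. An example is $\Sigma\times[0,\infty)$ with a metric $dt^2+f(t)^2g_\Sigma$, where $f$ decreases to $0$.

\begin{theorem}\label{thm:structure}
Suppose that $M$ has locally convex ends and no periodic geodesic. Then:
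\begin{enumerate}
\item[(a)] $M$ and all of its ends are aspherical, and the ends are $\pi_1$-injective;
\item[(b)] each non-identity deck transformation preserves exactly one lifted end, and no lifted end is preserved by all deck transformations;
\item[(c)] no end is cusp-like.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor}
Conjecture \ref{conj} holds, for any number of ends, in each of the following cases: $\pi_k(M)\neq 0$ for some $k\geq 2$; $\pi_1(M)$ is trivial, has torsion, or has a non-trivial abelian normal subgroup; some end is cusp-like.
\end{corollary}

Our last theorem shows that when the volume is finite, nets exist without any convexity assumption.

\begin{theorem}\label{thm:volume}
Let $M$ be compact or non-compact, and of finite volume. Then $M$ has a non-trivial geodesic net. Moreover, any finitely many geodesic segments can be approximated in $C^1$, as closely as desired, by edges of a single geodesic net. In particular, the union of all geodesic nets is dense in $M$, and there are infinitely many connected nets with distinct images.
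\end{theorem}

Let us compare these statements with earlier work. For surfaces, Conjecture \ref{conj} and the existence of a periodic geodesic in finite area follow from results of Thorbergsson \cite{Th} and Bangert \cite{Ba}. In higher dimensions the closest work is that of Dey \cite{D}, whose theorems assume that $C$ is connected. He proves the conjecture when $\pi_1(C)\to\pi_1(M)$ is onto, and when the conjugates of its image do not cover $\pi_1(M)$. He also shows that in a counterexample the spaces of non-contractible loops in $C$ and in $M$ are weakly equivalent. Thus, for one end, part (b) of Theorem \ref{thm:structure} and the $\pi_1$-injectivity are in essence due to him. The asphericity, part (c), the case of several ends and Theorem \ref{thm:two} go beyond \cite{D}.

Beach \cite{Be} recently found a flower with at most $(n+1)(n+2)/2$ petals, and with length bounded in terms of the volume, on manifolds that have both locally convex ends and finite volume. Her paper asks which non-compact manifolds of finite volume have geodesic nets. By Theorem \ref{thm:volume}, all complete ones do. For closed manifolds, density of nets was proved for generic metrics by Liokumovich and Staffa \cite{LS}; see also Talipov \cite{Ta}. Theorem \ref{thm:volume} extends the density theorem of \cite{LS} to all smooth metrics. It also confirms, for smooth metrics on closed manifolds, the conjecture in \cite{LS} that there are always infinitely many distinct nets.

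We do not settle Conjecture \ref{conj} in full, since we cannot exclude manifolds satisfying (a)--(c). The nets in Theorem \ref{thm:volume} have many vertices, and we have no bounds for their lengths or multiplicities.

Sections 2 and 3 prove Theorems \ref{thm:two} and \ref{thm:structure}, using a deformation of loops that is constructed in Section 6. Sections 4 and 5 prove Theorem \ref{thm:volume} and can be read independently.

\section{Loop spaces in the absence of periodic geodesics.}

In Sections 2, 3 and 6 we assume that $M$ has locally convex ends and no periodic geodesic. Let $\Lambda Y$ denote the space of continuous free loops in $Y$, and identify $Y$ with the constant loops. The following consequence of Birkhoff curve shortening is close to the deformations used in \cite{CLNR} and \cite{D}.

\begin{proposition}\label{prop:flow}
Let $K$ be a compact polyhedron and $f_0:K\to\Lambda M$ a continuous map. There is a homotopy $f_t$, $t\in[0,1]$, during which constant loops do not move and loops in $C$ stay in $C$, such that every loop $f_1(k)$ is constant or lies in $C$.
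\end{proposition}

Let $\tM$ be the universal cover, $G$ its deck group, $\tC$ the preimage of $C$, and $C_j$, $j\in J$, the lifted ends. The intersection of $C$ with a small ball about one of its points is star-shaped, so covering space theory applies to $C$. For $g\in G$ and a $g$-invariant set $Y\subset\tM$, put
$$P_gY=\{\sigma:[0,1]\to Y\text{ continuous}:\ \sigma(1)=g\sigma(0)\}.$$
These paths project to loops in $M$, and $P_1Y=\Lambda Y$. By homotopy lifting, Proposition \ref{prop:flow} applies to families in $P_g\tM$. If $g\neq1$, the projected loops are not contractible, so the whole family ends up in $\tC$.

\subsection{Ends and deck transformations.}

\begin{lemma}\label{lem:hom}
Every end $E$ has $H_{n-1}(E;\Z_2)\neq0$. The map $H_{n-1}(C;\Z_2)\to H_{n-1}(M;\Z_2)$ is not injective.
\end{lemma}

\begin{proof}
Choose a compact connected smooth domain $D$ with $\bar U$ in its interior. Some unbounded component of $M\setminus D$ lies in $E$. Take a proper ray that starts at a point $u\in U$, crosses $\partial D$ once and transversally, and then stays in this component. Intersection with the ray is a homomorphism $H_{n-1}(M\setminus\{u\};\Z_2)\to\Z_2$, equal to $1$ on both cycles $\partial D\cap E$ and $\partial D$. Hence these cycles are non-zero in $E$ and in $C$ respectively. The second one bounds in $M$.
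\end{proof}

\begin{lemma}\label{lem:fix}
The ends are $\pi_1$-injective, so all $C_j$ are simply connected. Every $g\neq1$ preserves exactly one lifted end, which we denote by $C_{j(g)}$.
\end{lemma}

\begin{proof}
Let $\gamma$ be a loop in $C$ that is contractible in $M$. Apply Proposition \ref{prop:flow} to a path of loops from $\gamma$ to a constant loop. The deformed path starts at a loop homotopic to $\gamma$ in $C$. Since $C$ is closed, it lies in $\Lambda C$ up to and including its first constant loop. So $\gamma$ is contractible in $C$.

Let $g\neq1$. Deforming one element of $P_g\tM$ gives a path in some $C_j$ from a point $x$ to $gx$. Thus $gC_j=C_j$. Suppose that also $gC_i=C_i$. The space $P_g\tM$ is path connected, so we can join an element of $P_gC_j$ to an element of $P_gC_i$. After the deformation this family has connected image in $\tC$ meeting both $C_j$ and $C_i$. Hence $i=j$.
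\end{proof}

\subsection{Splitting the homology of the loop space.}

\begin{lemma}\label{lem:split}
With any coefficients, the inclusions induce an isomorphism
\begin{equation}\label{eq:split}
\bigoplus_{j\in J}H_*(\Lambda C_j,C_j)\longrightarrow H_*(\Lambda\tM,\tM).
\end{equation}
\end{lemma}

\begin{proof}
Put $A=\tM\cup\Lambda\tC\subset\Lambda\tM$. Proposition \ref{prop:flow}, applied to discs with boundary in $A$, shows that $A\to\Lambda\tM$ is a weak equivalence.

For $x\in\tM$ let $r(x)$ be the minimum of $\delta$ and the injectivity radius of $M$ at the projection of $x$. Let $N\subset A$ be the open set of loops $\gamma$ contained in the open ball of radius $r(\gamma(0))$ about $\gamma(0)$. Radial contraction is a deformation retraction of $N$ onto $\tM$, and of $N\cap\Lambda\tC$ onto $\tC$. Excising the constant loops gives
$$H_*(A,\tM)\cong H_*(A,N)\cong H_*(\Lambda\tC,N\cap\Lambda\tC)\cong H_*(\Lambda\tC,\tC).$$
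Finally, $\Lambda\tC$ is the disjoint union of the spaces $\Lambda C_j$.
\end{proof}

We will use the \emph{sweep} homomorphism $H_{k-1}(\Lambda Y)\to H_k(Y)$ and its relative version. It takes the product with $[S^1]$ and applies the evaluation map $\Lambda Y\times S^1\to Y$.

\begin{lemma}\label{lem:cup}
At most one lifted end has non-zero reduced homology with $\Z_2$ coefficients.
\end{lemma}

\begin{proof}
We use $\Z_2$ coefficients. Suppose that $C_1$ and $C_2$ are two such lifted ends. Let $a\geq2$ be the lowest positive degree with $H_a(C_1)\neq0$. By the Serre spectral sequence of the path fibration, the based loop space $\Omega C_1$ has no reduced homology below degree $a-1$, and the sweep $H_{a-1}(\Omega C_1)\to H_a(C_1)$ is an isomorphism. Choose $\alpha\neq0$ in $H_{a-1}(\Omega C_1)$. For degree reasons $\alpha$ is primitive, that is, the diagonal map sends it to $\alpha\otimes1+1\otimes\alpha$. Its sweep is non-zero and $H_{a-1}(C_1)=0$, so $\alpha$ is non-zero in $H_{a-1}(\Lambda C_1,C_1)$. Choose $\beta$ in the same way for $C_2$.

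By \eqref{eq:split}, restriction is a ring isomorphism from $H^*(\Lambda\tM,\tM)$ to $\prod_jH^*(\Lambda C_j,C_j)$. Take a class $u$ in the factor of $C_1$ with $u(\alpha)=1$, and a class $v$ in the factor of $C_2$ with $v(\beta)=1$. Then $u(\beta)=v(\alpha)=0$ and $u\smile v=0$.

Conjugating by a fixed path, we regard $\alpha$ and $\beta$ as primitive classes in the same based loop space $\Omega\tM$. This does not change their images in $H_*(\Lambda\tM)$. The diagonal map sends their Pontryagin product $\alpha\beta$ to
$$\alpha\beta\otimes1+\alpha\otimes\beta+\beta\otimes\alpha+1\otimes\alpha\beta.$$
Since $u$ and $v$ have positive degrees, $(u\smile v)(\alpha\beta)=1$. This is a contradiction.
\end{proof}

\begin{lemma}\label{lem:nofix}
No lifted end is $G$-invariant. In particular, $G\neq1$.
\end{lemma}

\begin{proof}
First suppose that $\tC$ is connected; this is the case treated in \cite{D}. By Lemma \ref{lem:hom}, $C\to M$ is not a weak equivalence, so neither is $\tC\to\tM$. The last two spaces are simply connected. Let $m\geq2$ be the lowest degree with $\pi_m(\tM,\tC)\neq0$. By the Hurewicz theorem $H_{m-1}(\tM,\tC)=0$, and a non-zero class in $H_m(\tM,\tC)$ is represented by a map of the $m$-cube that sends one face to $\tC$ and all other faces to a base point. Regard the segments in one coordinate direction parallel to that face as loops. This exhibits our class as the sweep of an element of $H_{m-1}(\Lambda\tM,\Lambda\tC)$. But $Y$ is naturally a retract of $\Lambda Y$, so \eqref{eq:split} gives
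$$H_{m-1}(\Lambda\tM,\Lambda\tC)\cong H_{m-1}(\tM,\tC)=0,$$
a contradiction.

So there are at least two lifted ends. Suppose that $C_0$ is $G$-invariant. By Lemma \ref{lem:fix} every other lifted end has trivial stabilizer, and is therefore homeomorphic to an end. If $G\neq1$, its orbit has at least two members. If $G=1$, then $C_0$ is also an end. In both cases two lifted ends are homeomorphic to ends, which contradicts Lemmas \ref{lem:hom} and \ref{lem:cup}.
\end{proof}

\begin{lemma}\label{lem:asph}
All homotopy groups of $\tM$ and of the lifted ends vanish.
\end{lemma}

\begin{proof}
Assume inductively that these spaces are $(k-1)$-connected, where $k\geq2$. We show that their $k$-th integral homology groups vanish. If $Y$ is $(k-1)$-connected, then $\Lambda Y$ is $(k-2)$-connected and $\pi_{k-1}(\Lambda Y)\cong\pi_k(Y)$. By the Hurewicz theorem the sweep identifies $H_{k-1}(\Lambda Y,Y)=H_{k-1}(\Lambda Y)$ with $H_k(Y)$. Hence \eqref{eq:split} gives a $G$-equivariant decomposition
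\begin{equation}\label{eq:Hk}
H_k(\tM)=\bigoplus_jH_k(C_j).
\end{equation}

Let $g\neq1$, and let $Y$ be $\tM$ or $C_{j(g)}$. The fibration $P_gY\to Y$, $\sigma\mapsto\sigma(0)$, is the pullback of the path fibration over $Y\times Y$ by $(\mathrm{id},g)$. Its exact sequence identifies $\pi_{k-1}(P_gY)$ with the cokernel of $1-g$ on $\pi_k(Y)=H_k(Y)$. By Proposition \ref{prop:flow}, the map $\pi_{k-1}(P_gC_{j(g)})\to\pi_{k-1}(P_g\tM)$ is onto. In view of \eqref{eq:Hk}, this means that $1-g$ is onto on $\bigoplus_{j\neq j(g)}H_k(C_j)$.

By Lemma \ref{lem:fix}, the cyclic group generated by $g$ acts freely on $J\setminus\{j(g)\}$. So the cokernel of $1-g$ on this sum is the direct sum of the groups $H_k(C_j)$, one for each orbit. Therefore $H_k(C_j)=0$ for all $j\neq j(g)$. By Lemma \ref{lem:nofix}, every $j$ differs from $j(g)$ for some $g$. Thus all terms in \eqref{eq:Hk} vanish.
\end{proof}

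This proves parts (a) and (b) of Theorem \ref{thm:structure}. Since $M$ is an aspherical manifold, $G$ is torsion-free. By Lemmas \ref{lem:hom} and \ref{lem:asph}, the stabilizer of each lifted end is non-trivial, and hence infinite.

\section{Two minimization problems.}

By Lemma \ref{lem:fix}, every loop can be moved into an end. We now use two other ways of keeping a minimizing sequence near the core.

\subsection{Flowers with two petals.}

\begin{proof}[Proof of Theorem \ref{thm:two}]
Recall that we assume there is no periodic geodesic. By Lemmas \ref{lem:fix} and \ref{lem:nofix} we can choose $a\neq1$ and a conjugate $b$ of $a$ with $j(a)\neq j(b)$. Fix $k\geq1$. Then $b^k\neq1$ and $j(b^k)=j(b)$. Consider
$$F(x)=d(x,ax)+d(x,b^kx),\qquad x\in\tM.$$
Minimizing geodesics from $x$ to $ax$ and to $b^kx$ cannot both lie in $\tC$, for then $a$ and $b^k$ would preserve the same lifted end. So the projection of $x$ is within distance $F(x)$ of $U$.

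It follows that a minimizing sequence for $F$ has the form $g_iy_i$, with $g_i\in G$ and $y_i$ bounded. The elements $g_i^{-1}ag_i$ and $g_i^{-1}b^kg_i$ move $y_i$ by a bounded amount, so they range over a finite set. Pass to a subsequence along which both are constant and $y_i\to y$. Then $F(g_iy_i)=F(g_1y_i)$, so $F$ attains its minimum at $x=g_1y$. Minimizing geodesics from $x$ to $ax$ and to $b^kx$ project to two non-constant loops. By the first variation formula their four unit tangent vectors at the base point add up to zero. The two petals are different because $b^k\neq a^{\pm1}$.

A flower determines the pair $(a,b^k)$ up to simultaneous conjugation and finitely many choices of order and orientation of the petals. If $g$ conjugates $(a,b^k)$ to $(a,b^m)$, it preserves both $C_{j(a)}$ and $C_{j(b)}$. Then $g=1$ and $k=m$. So we obtain infinitely many flowers.
\end{proof}

\subsection{Cusp-like ends.}

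Here we look for a local minimum of length among loops that cross the core and then make a long excursion into an end.

\begin{proof}[Proof of Theorem \ref{thm:structure}(c)]
Let $Y$ be a lift of an end $E$, and $H$ its stabilizer. Choose $t\in G\setminus H$. By Lemma \ref{lem:fix}, $H\cap tHt^{-1}=1$. By local convexity, the inner metric $d_Y$ of $Y$ agrees locally with $d$. Any two points of $Y$ are joined by a shortest path in $Y$, and such a path is a geodesic of $\tM$.

The topological boundary of $E$ is compact and non-empty, so $\partial Y=HB$ for a compact set $B\subset\partial Y$. Fix $o\in B$ and put
$$\Delta=\max_{x\in B}d_Y(o,x),\qquad R=d(o,to)+2\Delta+1,\qquad |h|=d_Y(o,ho),$$
$$Q=\{(x,y)\in\partial Y\times\partial Y:\ d(y,tx)\leq R\}.$$
If $(x,y)\in Q$, $x\in aB$ and $y\in bB$ with $a,b\in H$, then $b^{-1}ta$ lies in a fixed finite subset of $G$. The map $(a,b)\mapsto b^{-1}ta$ is injective on $H\times H$. Hence $a$ and $b$ lie in a fixed finite set $A_0\subset H$, and $Q$ is compact. Consequently, for all $h\in H$ outside a finite set $A_1$, we have $x\neq hy$ for all $(x,y)\in Q$.

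For such an $h$, let $(x,y)$ minimize on $Q$ the function
$$\Phi_h(x,y)=d(y,tx)+d_Y(x,hy).$$
We claim that $d(y,tx)=R$. Suppose not. Follow a minimizing geodesic from $y$ to $tx$, and then a shortest path in $tY$ from $tx$ to $thy$. Both arcs are non-constant, and together they project to a closed curve in $M$.

If there is a corner at $tx$, cut it by a very short geodesic. The new path is strictly shorter and starts outside $tY$. Its maximal terminal arc in $tY$ begins at a point $tx'$ with $x'\in\partial Y$, no later than the end of the shortcut. So $d(y,tx')<R$ if the shortcut is small, and $\Phi_h(x',y)<\Phi_h(x,y)$. This is impossible. The other corner is excluded in the same way, using the path from $x$ through $hy$ to $htx$ and its maximal initial arc in $Y$. Thus the closed curve is a periodic geodesic. This contradiction proves the claim.

Now $\Phi_h(x,y)\leq\Phi_h(o,o)$ gives $d_Y(x,hy)\leq|h|-2\Delta-1$. Hence there are $a,b\in A_0$ with
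$$|a^{-1}hb|\leq|h|-1.$$
By induction, every $h\in H$ is a product of at most $2|h|+1$ elements of the finite set $A=A_0\cup A_0^{-1}\cup A_1$.

Suppose that $E$ is cusp-like. Shrink a wedge of loops representing the elements of $A$ and lift the homotopy. We get $o'\in Y$ with $d_Y(o',ao')\leq 1/4$ for all $a\in A$. Then
$$|h|\leq2d_Y(o,o')+\tfrac14(2|h|+1)\qquad\text{for all }h\in H.$$
So $|h|$ is bounded and $H$ is finite. But we saw at the end of Section 2 that $H$ is infinite.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Suppose that there is no periodic geodesic. By Theorem \ref{thm:structure}(b), commuting non-identity elements preserve the same lifted end. So a non-trivial abelian subgroup preserves a unique lifted end, and its normalizer preserves that end too. By (b) again, the subgroup is not normal. The other cases contradict (a), (c), or the fact that $G$ is non-trivial and torsion-free.
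\end{proof}

\section{Taut frameworks.}

In Sections 4 and 5, $M$ has finite volume. We use this only through the following consequence of the Poincar\'e recurrence theorem for the geodesic flow $\phi_t$ on the unit tangent bundle $T^1M$:
\begin{enumerate}
\item[(R)] for every non-empty open $N\subset T^1M$ there are arbitrarily large $t$ with $\phi_t(N)\cap N\neq\emptyset$.
\end{enumerate}
We first construct a net with positive \emph{real} weights, by linear duality. The duality between positive stresses and infinitesimal motions is a standard tool for Euclidean tensegrities and cable webs; see \cite{RW} and \cite{BMMS}.

A \emph{segment} is a unit speed geodesic $e:[0,l]\to M$ with $l>0$. It is \emph{regular} if its endpoints are not conjugate along it. A regular segment varies smoothly when its endpoints are moved, and its length is a smooth function $\ell_e$ of the endpoints. A \emph{field} $X$ on a subset of $M$ is any choice of a tangent vector at each of its points; no continuity is assumed. Put
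$$\partial_eX=\langle X(e(l)),e'(l)\rangle-\langle X(e(0)),e'(0)\rangle.$$
For regular $e$ this is $d\ell_e(X)$. It vanishes for every Killing field. We say that $X$ is \emph{expanding} on a set of segments if $\partial_eX\geq0$ for each of them.

\begin{definition}
A \emph{framework} is a finite set $\Gamma$ of regular segments. Its \emph{vertices} are their endpoints. It is \emph{taut} if every field on the vertices that is expanding on $\Gamma$ is the restriction of a Killing field of $M$.
\end{definition}

Stiemke's lemma says that finitely many linear functionals on a finite-dimensional space either satisfy a linear relation with positive coefficients, or are all non-negative, and not all zero, at some vector. So a taut framework has weights with
\begin{equation}\label{eq:stress}
\sum_{e\in\Gamma}w_e\,d\ell_e=0,\qquad w_e>0.
\end{equation}
This is the balancing condition with real weights.

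\subsection{Stars and anchors.}

A vector field is \emph{homothetic} if the Lie derivative of the metric along it is $2\lambda$ times the metric, for a constant $\lambda$.

\begin{lemma}\label{lem:W}
There is an open metric ball $W\subset M$ on which every homothetic vector field is the restriction of a Killing field of $M$.
\end{lemma}

\begin{proof}
A homothetic field is a Jacobi field along every geodesic, so on a connected open set it is determined by its $1$-jet at a point. The spaces of homothetic fields on concentric balls of radii $1,2,\dots$ are thus finite-dimensional, and the restriction maps between them are injective. From some radius on these maps are isomorphisms. Let $W$ be the ball of that radius. Each homothetic field $X$ on $W$ then extends to $M$. Along a unit speed geodesic $\gamma$ the function $\langle X,\gamma'\rangle$ has derivative $\lambda$, and (R) forces $\lambda=0$.
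\end{proof}

Fix such a $W$. Vectors $u_1,\dots,u_m$ \emph{positively span} $T_xM$ if every vector is a non-negative combination of them. This is an open condition. It implies that the $u_i$ satisfy a linear relation with positive coefficients, and that
\begin{equation}\label{eq:span}
|v|\leq c\max_i\langle v,u_i\rangle\qquad\text{for all }v\in T_xM,
\end{equation}
with a constant $c$ that also works for small perturbations of $x$ and the $u_i$.

Let $\Omega$ be the set of points $x\in M$ from which there are finitely many regular segments that end in $W$ and whose initial vectors positively span $T_xM$.

\begin{lemma}\label{lem:Omega}
The set $\Omega$ is open and dense, and contains $W$.
\end{lemma}

\begin{proof}
Only density needs an argument. Let $O\subset T^1M$ be the open set of vectors whose geodesic meets $W$ at some positive time. By completeness $O$ meets every fiber. Conjugate points along a geodesic are isolated, so each vector in $O$ starts a regular segment ending in $W$.

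The set $O\cap(-O)$ is dense in $O$. Indeed, let $N\subset O$ be a small open set, so that $\phi_\tau(N)$ lies over $W$ for some $\tau>0$. By (R) there are $u\in N$ and $t>\tau$ with $v=\phi_t(u)\in N$. The geodesic of $-v$ is in $W$ at time $t-\tau$.

Given $x\in M$, choose a basis $v_1,\dots,v_n$ of $T_xM$ in $O$. In a local trivialization take neighborhoods $B\times N_i\subset O$ of the $v_i$, so small that any choice of one vector from each, over the same point, is a basis. The projection of $(B\times N_i)\cap(-O)$ to $B$ is open and dense. At a point lying in all $n$ projections, $O$ contains a basis and its negative. Such points belong to $\Omega$ and are dense in $B$.
\end{proof}

Choose $\rho>0$ smaller than the injectivity radius on $\bar W$, and so small that for $z\in\bar W$ and $0<d(z,y)<\rho$ the Hessian of $d(\cdot,y)$ at $z$ is positive definite on the orthogonal complement of the gradient. Given a finite set $S_0$, the \emph{star} $\St(z)$ consists of the minimizing segments from $z$ to the points $y\in S_0$ with $0<d(z,y)<\rho$. By compactness of $\bar W$ and density of $\Omega$, we can fix a finite $S_0\subset\Omega$ such that the initial vectors of $\St(z)$ positively span $T_zM$ for every $z\in\bar W$.

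For each $x\in\Omega$ choose segments from $x$ to points $z_i\in W$ as in the definition of $\Omega$. These segments and the stars $\St(z_i)$ form a framework $A_x$, the \emph{anchor} of $x$. Observe that
\begin{equation}\label{eq:oneway}
\partial_eX\geq0\quad\Longrightarrow\quad\langle X(e(0)),e'(0)\rangle\leq|X(e(l))|.
\end{equation}
Apply \eqref{eq:span} and \eqref{eq:oneway} first at the points $z_i$ and then at $x$. We obtain a constant $c(x)\geq1$ such that, whenever $X$ is expanding on $A_x$,
\begin{equation}\label{eq:anchor}
|X|\leq c(x)\max_{S_0}|X|\quad\text{at all vertices of }A_x.
\end{equation}

\subsection{From recurrence to tautness.}

Let $\mathcal E$ be the set of regular segments with both endpoints in $\Omega$. It contains all anchors. It is dense among all segments: first change the length slightly to make a segment regular, and then move its endpoints into $\Omega$.

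\begin{lemma}\label{lem:Killing}
A field $X$ on $\Omega$ that is expanding on $\mathcal E$ is the restriction of a Killing field.
\end{lemma}

\begin{proof}
The segments from $x\in\Omega$ to the points $z_i$ persist when $x$ is moved slightly and the $z_i$ are kept fixed. So $X$ is locally bounded on $\Omega$, by \eqref{eq:span} and \eqref{eq:oneway}.

Let $e=\gamma|_{[0,l]}\in\mathcal E$, where $\gamma$ is a complete geodesic. Choose $\tau>0$, smaller than the injectivity radii at the endpoints of $e$, with $\gamma(-\tau),\gamma(l+\tau)\in\Omega$. Apply (R) to small neighborhoods of $\gamma'(-\tau)$ and use the density of $\mathcal E$. We get segments $\sigma_k\in\mathcal E$ whose initial vectors tend to $\gamma'(l+\tau)$ and whose final vectors tend to $\gamma'(-\tau)$. Let $\alpha_k$ be the minimizing segment from $\gamma(l)$ to the start of $\sigma_k$, and $\beta_k$ the one from the end of $\sigma_k$ to $\gamma(0)$. For large $k$ they belong to $\mathcal E$.

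The segments $e,\alpha_k,\sigma_k,\beta_k$ form a closed curve. The sum
$$\partial_eX+\partial_{\alpha_k}X+\partial_{\sigma_k}X+\partial_{\beta_k}X$$
equals the sum, over the four corners, of the scalar product of $X$ with the incoming minus the outgoing unit vector. These differences tend to zero, and $X$ stays bounded at the corners. All four summands are non-negative, so $\partial_eX=0$.

Given $p\in M$, choose $y_1,\dots,y_n\in\Omega$ close to $p$ and in linearly independent directions from it. For $x$ near $p$, the equations $\partial_eX=0$ for the $n$ minimizing segments from $x$ to the $y_i$ have a unique solution $X(x)$, which is smooth in $x$. On $\Omega$ it is the given field. Since $\Omega$ is dense, these local solutions define a smooth vector field on $M$. By continuity $\partial_eX=0$ for all segments, which is the Killing equation.
\end{proof}

\begin{proposition}\label{prop:taut}
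Every finite set $\Gamma'\subset\mathcal E$ is contained in a taut framework whose vertices include $S_0$.
\end{proposition}

\begin{proof}
We claim that there is a finite $\Gamma_0\subset\mathcal E$ such that every field on $\Omega$ that is expanding on $\Gamma_0$ agrees on $S_0$ with a Killing field.

Suppose not. Let $\Theta$ be the set of fields $X$ on $\Omega$ such that $|X(x)|\leq c(x)$ for all $x$, and $X|_{S_0}$ is a unit vector of $\bigoplus_{y\in S_0}T_yM$ orthogonal to the restrictions of all Killing fields. It is compact in the product topology. Let $\Gamma\subset\mathcal E$ be finite. By our assumption, some field is expanding on $\Gamma$ and on the anchors of its vertices, but does not agree on $S_0$ with a Killing field. Subtract a Killing field and rescale to get the required normalization on $S_0$. Then replace the field by zero at all points other than those of $S_0$ and the vertices of $\Gamma$. By \eqref{eq:anchor}, the result is an element of $\Theta$ that is expanding on $\Gamma$.

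The conditions $\partial_eX\geq0$ are closed, so by compactness some $X\in\Theta$ is expanding on all of $\mathcal E$. This contradicts Lemma \ref{lem:Killing} and proves the claim.

Now take $\Gamma_0\cup\Gamma'$, and add the anchors of its vertices and of the points of $S_0$. If a field is expanding on the resulting framework, then after subtracting a Killing field it vanishes on $S_0$. Every vertex belongs to one of the added anchors, so the field vanishes at all vertices by \eqref{eq:anchor}.
\end{proof}

\section{From real weights to integer multiplicities.}

A non-degenerate critical point of a weighted length survives when the weights are changed to nearby rational numbers. We cannot perturb the metric to achieve non-degeneracy, so we enlarge the framework instead.

\subsection{Attachments.}

Fix a taut framework $\Gamma$ with vertex set $S\supset S_0$. Let $P=M^S$ be the space of positions of the vertices, and $x^0\in P$ the given position. Let $\mathfrak k\subset T_{x^0}P$ consist of the restrictions of Killing fields. By tautness, $\mathfrak k$ is the common kernel of the $d\ell_e$, $e\in\Gamma$.

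\begin{definition}
An \emph{attachment} consists of a finite set $Z$ of new vertices, with positions $z^0\in M^Z$, and finitely many regular segments with positive weights joining vertices of $S\sqcup Z$. Different vertices may occupy the same point of $M$. We require that the total weighted length $L(x,z)$ satisfy
$$d_zL=0\quad\text{and}\quad\Hess_zL>0\quad\text{at }(x^0,z^0).$$
The \emph{value} of the attachment is the smooth function $V(x)=\min_zL(x,z)$, for $x$ near $x^0$, where the minimum is over $z$ near $z^0$.
\end{definition}

The empty attachment has value $0$. Values are closed under multiplication by positive numbers and, by taking disjoint unions, under addition. They are invariant under the flows of Killing fields.

Let $\mathcal F$ be the set of functions
$$F=V+\sum_{e\in\Gamma}w_e\ell_e,$$
where $V$ is a value, all $w_e>0$, and $dF(x^0)=0$. It is non-empty by \eqref{eq:stress}. Choose $F\in\mathcal F$ whose Hessian at $x^0$ has the largest possible rank, and let $K$ be the kernel of this Hessian. By invariance, $K\supset\mathfrak k$.

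\begin{proposition}\label{prop:kernel}
$K=\mathfrak k$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:volume}, assuming Proposition \ref{prop:kernel}]
Approximate the given segments by a non-empty finite set $\Gamma'\subset\mathcal E$, and take $\Gamma\supset\Gamma'$ from Proposition \ref{prop:taut}. Choose $F$ as above. Let $L(x,z)$ be the weighted length of all segments used to define $F$, including those of $\Gamma$. Let $P'\subset P$ be a small submanifold through $x^0$ with tangent space complementary to $\mathfrak k$.

The block $\Hess_zL$ of $\Hess L$ is invertible, and its Schur complement is $\Hess F$. So $(x^0,z^0)$ is a non-degenerate critical point of $L$ on $P'\times M^Z$. By the implicit function theorem, for all nearby weights there is a nearby critical point on $P'\times M^Z$. Choose these weights positive and rational.

At the new point, the Killing fields acting on all vertices, together with the tangent space of $P'\times M^Z$, span the tangent space of $P\times M^Z$. Killing fields preserve any weighted length, so the point is critical on $P\times M^Z$. This is the balancing condition at every vertex. Multiplying the weights by a common denominator gives a geodesic net. It has edges as close as we like to the segments of $\Gamma'$.

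Finally, each connected component of a net is a net, and finitely many nets cannot have dense union since $n\geq2$.
\end{proof}

\subsection{The kernel of the Hessian.}

\begin{proof}[Proof of Proposition \ref{prop:kernel}]
Let $X\in K$. In this proof a double prime denotes the second derivative in $s$ at $s=0$.

\smallskip\noindent
\emph{Step 1. There is a curve $x(s)$ in $P$, with $x(0)=x^0$ and velocity $X$, such that $V(x(s))''=0$ for every value $V$.}

Since $dV(x^0)$ vanishes on $\mathfrak k$, it equals $\sum_{e\in\Gamma}a_e\,d\ell_e$ for some real $a_e$. For any such choice put $R=V-\sum a_e\ell_e$. Then $F+\varepsilon R\in\mathcal F$ for small $\varepsilon>0$. The Hessian of $F+\varepsilon R$ is invertible on a fixed complement of $K$, and the corresponding Schur complement is $\varepsilon\Hess R|_K+O(\varepsilon^2)$. By maximality of the rank, $\Hess R|_K=0$. So
\begin{equation}\label{eq:R}
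V(x(s))''=\sum_{e\in\Gamma}a_e\,\ell_e(x(s))''
\end{equation}
for every curve through $x^0$ with velocity $X$.

Take $V=0$. Then \eqref{eq:R} says that the vector $(\ell_e(x(s))'')_{e\in\Gamma}$ is orthogonal to all linear relations among the $d\ell_e$. Hence it equals $(d\ell_e(Y))_{e\in\Gamma}$ for some $Y\in T_{x^0}P$. Subtract $Y$ from the acceleration of the curve. Now all $\ell_e(x(s))''$ vanish, and \eqref{eq:R} gives the assertion. Fix this curve.

\smallskip\noindent
\emph{Step 2. There are smooth vector fields $\xi,\eta$ on $W$ such that the maps $f_s(z)=\exp_z(s\xi(z)+\frac12s^2\eta(z))$ have the following property.}
\begin{enumerate}
\item[$(*)$] \emph{If each endpoint of a regular segment $e$ is either a vertex of $S$ moved by $x(s)$, or a point of $W$ moved by $f_s$, then $\ell_e''=0$.}
\end{enumerate}

Let $Z\subset W$ be finite, regarded as a set of new vertices. Let $E$ consist of the stars $\St(z)$, $z\in Z$, and any finitely many further regular segments joining vertices of $S\sqcup Z$. Let $B$ be the vector space of real weights $b$ on $E$ whose weighted length $L_b$ has $d_zL_b=0$. Let $B^+\subset B$ be the open convex cone of weights that define attachments.

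This cone is not empty. Each star has positive weights that are balanced at its center. For these weights the Hessian at the center is positive definite, by the choice of $\rho$ and because the segments are not all parallel. Give the further segments a small weight $\varepsilon>0$, and restore the balance by changing the weights of the stars by $O(\varepsilon)$.

Move the vertices of $Z$ along a curve $z(s)$ with initial velocity $\zeta$. For $b\in B$ the number
$$q_b(\zeta)=L_b(x(s),z(s))''$$
does not depend on the acceleration of $z(s)$, and is linear in $b$. For $b\in B^+$ it is a quadratic polynomial in $\zeta$ with positive definite leading part. If $V_b$ is the corresponding value, then $L_b(x(s),z(s))\geq V_b(x(s))$. Equality holds at $s=0$, and it holds for all small $s$ when $z(s)$ is the minimizer. So $\min q_b=V_b(x(s))''=0$ by Step 1.

For $b,b'\in B^+$ the non-negative functions $q_b$, $q_{b'}$ and $q_b+q_{b'}=q_{b+b'}$ each have exactly one zero. Hence all $q_b$, $b\in B^+$, vanish at the same $\zeta$. By linearity $q_b(\zeta)=0$ for all $b\in B$. Thus, for this velocity, $(\ell_e'')_{e\in E}$ is orthogonal to all linear relations among the $d_z\ell_e$. As in Step 1, we can choose the acceleration of $z(s)$ so that $\ell_e''=0$ for every $e\in E$.

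The resulting velocity and acceleration of a point $z\in Z$ do not depend on $Z$ or $E$. To see this, take any subset of $\St(z)$ whose initial vectors positively span, and give it positive balanced weights. This is an attachment with one new vertex. Its function $q$ also has minimum $0$, so the velocity of $z$ must be its unique minimizer. The equations $\ell_e''=0$ for this subset then determine the acceleration. Call these vectors $\xi(z)$ and $\eta(z)$.

For $z$ near a given point $z_0$ we may use the segments from $z$ to the outer endpoints of $\St(z_0)$, with balanced weights depending smoothly on $z$. So $\xi$ and $\eta$ are smooth. Any regular segment as in $(*)$ can be included in $E$, and $\ell_e''$ depends only on the velocities and accelerations of its endpoints. This proves $(*)$.

\smallskip\noindent
\emph{Step 3. The field $\xi$ is homothetic.}

Let $v$ be a unit vector at $z\in W$. The function $d(f_s(z),f_s(\exp_ztv))/t$, defined for small $s$ and small $t>0$, extends smoothly to $t=0$ with value $|df_s(v)|$. So $(*)$ gives
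\begin{equation}\label{eq:speed}
|df_s(v)|''=0.
\end{equation}
Denote the metric by $\mathbf g$, and write $f_s^*\mathbf g=\mathbf g+s\,\mathbf h+s^2\mathbf k+O(s^3)$. Then \eqref{eq:speed} is the polynomial identity
$$\mathbf h(v,v)^2=4\,\mathbf g(v,v)\,\mathbf k(v,v)$$
on each tangent space. A positive definite quadratic form in $n\geq2$ variables is irreducible over $\R$. So $\mathbf h=2\lambda\mathbf g$ for a smooth function $\lambda$ on $W$.

It remains to see that $\lambda$ is constant. This is a case of Weyl's observation that a conformal and projective field is homothetic. Let $\gamma$ be a short minimizing segment in $W$. The length of $f_s\circ\gamma$ has zero second derivative by \eqref{eq:speed}, and so does the distance between its endpoints by $(*)$. The boundary terms in the two second variation formulas agree. Hence the normal part $\xi^\perp$ of $\xi$ along $\gamma$ has the same index form as the normal Jacobi field with the same end values. By the index lemma, $\xi^\perp$ is that Jacobi field. So the geodesic curvature of $f_s\circ\gamma$ is $O(s^2)$.

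On the other hand, the curvature vector of $\gamma$ in the metric $f_s^*\mathbf g=(1+2s\lambda)\mathbf g+O(s^2)$ is $-s(\nabla\lambda)^\perp+O(s^2)$. Therefore $\nabla\lambda$ is tangent to every short segment. Since $n\geq2$ and $W$ is connected, $\lambda$ is constant.

\smallskip\noindent
\emph{Step 4. $X\in\mathfrak k$.}

By Lemma \ref{lem:W}, $\xi$ extends to a Killing field of $M$. Compose both $x(s)$ and $f_s$ with its flow for time $-s$. This preserves $(*)$, changes $X$ by an element of $\mathfrak k$, and makes the initial velocity of $f_s$ zero. We show that now $X=0$.

Let $p\in S$, and let $\gamma$ be a unit speed geodesic from $p$ that meets $W$ at a positive time. Choose close times $0<t_1<t_2$ such that $\gamma([t_1,t_2])\subset W$ and no $t\in[t_1,t_2]$ is conjugate to $0$. Let $\ell_1,\ell_2,\ell_3$ be the length functions of the regular segments $\gamma|_{[0,t_1]}$, $\gamma|_{[0,t_2]}$ and $\gamma|_{[t_1,t_2]}$. The function $\ell_1+\ell_3-\ell_2$ of the three endpoints has zero differential. By $(*)$, its second derivative in the direction $(X(p),0,0)$ vanishes.

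For $t\in[t_1,t_2]$ let $J_t$ be the normal Jacobi field along $\gamma$ with $J_t(0)=X(p)^\perp$ and $J_t(t)=0$. Its index form on $[0,t]$ is $I(t)=-\langle J_t'(0),J_t(0)\rangle$, and we have just shown that $I(t_1)=I(t_2)$. The Jacobi field $N=\partial J_t/\partial t$ satisfies $N(0)=0$ and $N(t)=-J_t'(t)$. Since $\langle N',J_t\rangle-\langle N,J_t'\rangle$ is constant along $\gamma$,
$$\frac{dI}{dt}=-\langle N'(0),J_t(0)\rangle=-|J_t'(t)|^2.$$
So $J_t'(t)=0$, hence $J_t=0$, and $X(p)$ is parallel to $\gamma'(0)$. The possible vectors $\gamma'(0)$ form a non-empty open subset of the unit sphere. Since $n\geq2$, we conclude that $X(p)=0$.
\end{proof}

\section{Shortening families of loops.}

It remains to prove Proposition \ref{prop:flow}. We again assume that $M$ has locally convex ends and no periodic geodesic. The construction is the midpoint version of Birkhoff's process, stopped far from the core. Every operation below uses only minimizing geodesics of length less than $\delta$ between points already constructed. So loops in $C$ stay in $C$, and constant loops do not move.

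Choose a fine uniform partition of $S^1$. Replace each loop $f_0(k)$ by the inscribed geodesic polygon, moving points with the same parameter along short geodesics. These polygons have length at most some $L>0$. Let $\chi:M\to[0,1]$ be continuous, compactly supported, and equal to $1$ on the closed $L$-neighborhood of $\bar U$. Let $D$ be a compact set containing all our polygons and the closed $L$-neighborhood of the support of $\chi$. Fix $0<r<\delta$ with $4r$ less than the injectivity radius on $D$. After subdividing, each polygon has $N$ vertices $x_1,\dots,x_N$, and sides of lengths $d_i=d(x_i,x_{i+1})\leq r$. Its \emph{energy} is $\sum d_i^2\leq Nr^2$.

One \emph{step} moves every $x_i$ a fraction $s$ of the way along the side $x_ix_{i+1}$, where $s$ increases from $0$ to $\chi(x_1)/2$. Here $\chi(x_1)$ is evaluated at the start of the step. The new $i$-th side has length at most $(1-s)d_i+sd_{i+1}$. So the longest side, the length and the energy do not increase. A polygon that moves has a vertex in the support of $\chi$, so all vertices stay in $D$. Hence steps can be repeated, and they depend continuously on the polygon.

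Consider the compact set of $N$-gons that meet $\bar U$, have sides at most $r$, and have length between $r/2$ and $L$. For these, a step replaces the vertices by the midpoints of the sides. The energy can stay the same only if all sides are equal and there are no corners, that is, only for a periodic geodesic. So on this set a step lowers the energy by at least some $c>0$.

Perform more than $Nr^2/c$ steps. Then every polygon lies in $C$ or has length less than $r/2$. Otherwise it would have met $U$ and had length at least $r/2$ at all earlier steps, and its energy would be negative.

Finally, take a continuous function $\theta:[0,\infty)\to[0,1]$ equal to $1$ on $[0,r/2]$ and to $0$ on $[r,\infty)$. Move each point of a polygon of length $l\leq r$ a fraction $\theta(l)$ of the way towards $x_1$ along the minimizing geodesic, and leave longer polygons unchanged. Now every loop is constant or lies in $C$. This proves Proposition \ref{prop:flow}. \qed

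\begin{thebibliography}{BMMS}

\bibitem[Ba]{Ba} V. Bangert, \emph{Closed geodesics on complete surfaces}, Math. Ann. 251 (1980), 83--96.

\bibitem[Be]{Be} I. Beach, \emph{The shortest geodesic flower on a manifold with locally convex ends and finite volume}, arXiv:2605.12642.

\bibitem[BMMS]{BMMS} G. Bouchitt\'e, O. Mattei, G. W. Milton and P. Seppecher, \emph{On the forces that cable webs under tension can support and how to design cable webs to channel stresses}, Proc. R. Soc. A 475 (2019).

\bibitem[CLNR]{CLNR} G. R. Chambers, Y. Liokumovich, A. Nabutovsky and R. Rotman, \emph{Geodesic nets on non-compact Riemannian manifolds}, arXiv:2205.09242.

\bibitem[D]{D} A. Dey, \emph{Existence of closed geodesics on certain non-compact Riemannian manifolds}, arXiv:2308.00217.

\bibitem[LS]{LS} Y. Liokumovich and B. Staffa, \emph{Generic density of geodesic nets}, Selecta Math. (N.S.) 30 (2024), Art. 14; arXiv:2107.12340.

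\bibitem[RW]{RW} B. Roth and W. Whiteley, \emph{Tensegrity frameworks}, Trans. Amer. Math. Soc. 265 (1981), 419--446.

\bibitem[Ta]{Ta} T. Talipov, \emph{Generic density of stationary geodesic nets that are not closed geodesics}, arXiv:2510.02588.

\bibitem[Th]{Th} G. Thorbergsson, \emph{Closed geodesics on non-compact Riemannian manifolds}, Math. Z. 159 (1978), 249--258.

\end{thebibliography}

\end{document}
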